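\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\Zm}{{\mathbb Z}}
\newcommand{\Em}{{\mathbb E}}
\newcommand{\Pm}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\var}{\mathop{\rm var}\nolimits}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\Ent}{\mathop{\rm Ent}\nolimits}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title{Sublinear variance for first passage percolation\\ with a finite range of dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
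We bound the variance of the passage time $T(0,x)$ in first passage percolation on $\Zm^d$, $d\geq 2$, when the weights are stationary, lie between two positive constants, and have a finite range of dependence. They need not be functions of independent variables, nor satisfy any functional inequality. In this generality the best bound available was of order $|x|$. We prove that the variance is $O(|x|\log\log|x|/(\log |x|)^{1/(d+2)})$. The variance is also sublinear for the metric problem of a convex Hamilton-Jacobi equation with a finite range of dependence. The proof applies an inequality of Talagrand type to the conditional expectation of $T(0,x)$ given a family of separated cells.
\end{abstract}

\section{Introduction}

The subject of this paper is the passage time
\be
T(x,y,\omega)=\inf_{\gamma:\,x\to y}\ell(\gamma,\omega) \label{Tdef}
\ee
in dimension $d\geq2$, where $\ell(\gamma,\omega)$ is the cost of the path $\gamma$ in a stationary random environment $\omega$. The basic example is first passage percolation on $\Zm^d$, in which each edge $e$ has a random weight $t_e$ and $\ell$ is the sum of the weights along $\gamma$. We show that the variance of $T(0,x)$ is $o(|x|)$ whenever the local costs lie between two positive constants and have a finite range of dependence.

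For independent weights, Kesten \cite{Kes} proved that $\var T(0,x)\leq C|x|$. Benjamini, Kalai, and Schramm \cite{BKS} improved this to $C|x|/\log|x|$ for two-valued weights, and their bound now holds for very general distributions \cite{BR,DHS}. In quantitative homogenization, independence is customarily replaced by a finite range of dependence. Armstrong, Cardaliaguet, and Souganidis \cite{ACS} carried Kesten's martingale argument over to that setting, and obtained concentration on the scale $|x|^{1/2}$. As far as we know, it has remained open whether a finite range of dependence is enough to make the fluctuations smaller than this.

The obstacle is that the method of \cite{BKS} rests on hypercontractivity of a product measure. That method adapts to local functions of i.i.d.\ variables, but there are finitely dependent fields which are not of this form \cite{BGM,HL}. Van den Berg and Kiss \cite{vdBK} treated finitary functions of i.i.d.\ variables, under tail conditions on the coding. Spinka \cite{Spi} showed that finitely dependent fields do have finitary codings, but we know of no tail bound that would bring them within the scope of \cite{vdBK}.

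We now describe a setting that covers both lattice and continuum models. Fix $0<a<b$ and $R\geq1$. Let $X$ be either $\Rm^d$ or the union of the closed nearest-neighbor edges of $\Zm^d$. A {\em path} is a piecewise linear curve $\gamma:[0,|\gamma|]\to X$, parameterized by arc length. For $z\in\Zm^d$ let $Q_z=z+[0,1)^d$, and write $[y]=z$ if $y\in Q_z$. Let $\cB$ be the set of Borel functions $[0,1)^d\times S^{d-1}\to[a,b]$, with the supremum norm. An environment is a family $\omega=(\omega_z)_{z\in\Zm^d}$ of elements of $\cB$, and the cost in (\ref{Tdef}) is
\[
\ell(\gamma,\omega)=\int_0^{|\gamma|}\omega_{[\gamma(s)]}\big(\gamma(s)-[\gamma(s)],\gamma'(s)\big)\,ds.
\]
The cost is not assumed to be symmetric under reversal of $\gamma$.

Fix a compact set $\cA\subset\cB$, and let $\Omega=\cA^{\Zm^d}$. We put $h(\eta)=1+\log N(\eta)$, where $N(\eta)$ is the least number of Borel sets of diameter at most $\eta$ that partition $\cA$. A probability measure on $\Omega$ is {\em $\rho$-dependent} if the restrictions $\omega_S$ and $\omega_{S'}$ are independent for all $S,S'\subset\Zm^d$ with $\dist(S,S')>\rho$. Our main result is the following.

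\begin{theorem}\label{main}
Let $d\geq2$, and let $\Pm$ be an $R$-dependent probability measure on $\Omega$ which is invariant under the translations of $\Zm^d$. There is a constant $C$, depending only on $d$, $a$, $b$, and $R$, such that
\be
\var T(0,x)\leq C|x|\left(\frac{\log L}{L}+\frac{L^{d+1}h(1/L)}{\log|x|}\right) \label{mainbound}
\ee
for all $x\in X$ and all $L$ with $2\leq L\leq\log|x|$. In particular, $\var T(0,x)=o(|x|)$ as $|x|\to\infty$.
\end{theorem}

The last assertion follows by sending first $|x|$ and then $L$ to infinity. When $h$ is known, optimizing over $L$ gives a rate.

\begin{cor}\label{cor:lattice}
Let $(t_e)$ be stationary weights on the edges of $\Zm^d$, $d\geq2$, with values in $[a,b]$. Suppose that the weights on any two sets of edges at distance greater than $R$ are independent. Then, with $C=C(d,a,b,R)$,
\[
\var T(0,x)\leq C\,\frac{|x|\log\log|x|}{(\log|x|)^{1/(d+2)}},\quad\forall\;x\in\Zm^d,\;\;|x|\geq16.
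\]
\end{cor}

The second application is to the metric problem studied in \cite{ACS}. Let $H(p,y)$ be a random function on $\Rm^d\times\Rm^d$. We suppose that its law is invariant under integer translations of $y$, and that its restrictions to $\Rm^d\times S$ and $\Rm^d\times S'$ are independent if $\dist(S,S')>R$. We also suppose that $H$ is convex in $p$, that $H(0,y)\leq0$, and that $H\to\infty$ as $|p|\to\infty$, uniformly in $y$ and in the realization. For $\mu>0$ let
\[
m_\mu(x)=\sup\{u(x)-u(0)\;|\;u\text{ is Lipschitz and }H(Du(y),y)\leq\mu\text{ a.e.}\}.
\]

\begin{cor}\label{cor:HJ}
Let $d\geq2$, and suppose that $H$ has a deterministic modulus of continuity on each set $\{|p|\leq r\}\times\Rm^d$. Then $\var m_\mu(x)=o(|x|)$. If these moduli are linear, there is a constant $C$ such that
\[
\var m_\mu(x)\leq C\,\frac{|x|\log\log|x|}{(\log|x|)^{1/(3d+1)}},\quad\forall\;|x|\geq16.
\]
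\end{cor}

We do not recover the full factor $1/\log|x|$ that is known for independent weights, and we do not expect these powers of the logarithm to be optimal.

Our source of logarithmic gain is the following version of Talagrand's inequality \cite{Tal}, due to Falik and Samorodnitsky \cite{FS} and Bena\"im and Rossignol \cite{BR}. Since the dependence on $p$ matters to us, a proof is included in the appendix. For a function $G$ of independent variables $(Y_k)_{k\in\cI}$, let $\Delta_kG=G-\Em[G\,|\,(Y_j)_{j\neq k}]$.

\begin{theorem}\label{tool}
Let $\cI$ be finite and $0<p\leq1/4$. Suppose that each $Y_k$ takes finitely many values, each with probability at least $p$. Then every nonconstant $G$ satisfies
\[
\var(G)\,\log\frac{\var(G)}{\sum_k\|\Delta_kG\|_1^2}\leq2\log(1/p)\sum_k\|\Delta_kG\|_2^2.
\]
\end{theorem}

To produce independent variables, we cut $\Zm^d$ into cells of size $L$ separated by thin corridors. The corridors cannot be discarded, since this could change $T$ by an amount of order $|x|/L$, far above the scale of its fluctuations. We average over them instead, by conditioning on a finite description $Y$ of the cells. The main observation is that the environment still has a finite range of dependence, of order $L$, after this conditioning. A martingale argument then shows that the conditional variance is only $O(|x|\log L/L)$. What remains is the variance of $\Em[T\,|\,Y]$, which is a function of independent variables.

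Several ingredients come from earlier work. The martingale is a refinement of the one in \cite{ACS}, which reveals the environment along the reachable set. To make the influences small we use the averaging argument of \cite{BKS}, in the form given by Alexander and Zygouras \cite{AZ}. The comparison (\ref{compare}) for approximate minimizers is the one used by Matic and Nolen \cite{MN}, who proved a bound $O(t/\log t)$ for a control problem with an i.i.d.\ potential. Sampling a finitely dependent field on separated cells is also the first step in \cite{Spi}. Armstrong and Bou-Rabee \cite{AB} likewise apply an inequality of the above type to a conditional expectation given finitely valued block variables.

Stronger bounds are known for special environments. For rotationally invariant local functions of white noise or of a Poisson process, Basu, Sidoravicius, and Sly \cite{BSS} and Armstrong and Bou-Rabee \cite{AB} obtain a variance bound $|x|^{1-\varepsilon}$. These results use both the rotational symmetry and the underlying product structure. Variance bounds for metrics built from Gaussian fields were obtained by Dewan \cite{Dew}.

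Section \ref{sec:paths} collects properties of nearly minimizing paths and proves the martingale estimate. Theorem \ref{main} is proved in Section \ref{sec:main}, apart from two estimates which are postponed to Section \ref{sec:tech}. The corollaries and Theorem \ref{tool} are proved in Section \ref{sec:app}.

\section{Properties of nearly minimizing paths}\label{sec:paths}

Throughout, $C,C_0,C_1,\dots$ denote constants depending only on $d$, $a$, $b$, and $R$, and $C$ may change from line to line. We fix $x\in X$ and $L$ as in Theorem \ref{main}, and write
\[
n=|x|,\qquad \delta=n^{-d},\qquad T=T(0,x,\omega).
\]
For $\varepsilon>0$, a path from $y$ to $y'$ is an {\em $\varepsilon$-minimizer} if its cost is at most $T(y,y',\omega)+\varepsilon$.

\subsection*{Deterministic bounds}

\begin{lemma}\label{lem:det}
Let $\omega\in\cB^{\Zm^d}$. Then $T(y,y',\omega)\leq C(1+|y-y'|)$ for all $y,y'\in X$. If $\gamma$ is an $\varepsilon$-minimizer from $y$ to $y'$ with $\varepsilon\leq1$, then so is each subpath between its own endpoints, and
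\be
|t-s|\leq C(1+|\gamma(t)-\gamma(s)|),\quad\forall\;s,t\in[0,|\gamma|]. \label{straight}
\ee
In particular, $\gamma$ spends time at most $C(1+r)$ in any set of diameter $r$. Finally, if $\omega'\in\cB^{\Zm^d}$ and the numbers $w_z$ satisfy $\omega_z\leq\omega'_z\leq\omega_z+w_z$ for all $z$, then
\be
0\leq T(y,y',\omega')-T(y,y',\omega)\leq\varepsilon+\int_0^{|\gamma|}w_{[\gamma(s)]}\,ds. \label{compare}
\ee
\end{lemma}

\noindent{\bf Proof of Lemma \ref{lem:det}:} Two points $y,y'\in X$ are joined by a path of length at most $C(1+|y-y'|)$, which gives the first bound. If a subpath were not an $\varepsilon$-minimizer, replacing it would lower the cost of $\gamma$ by more than $\varepsilon$. Hence $a|t-s|\leq T(\gamma(s),\gamma(t),\omega)+1$ for $s<t$, which gives (\ref{straight}). For (\ref{compare}), use $\gamma$ as a competitor in the environment $\omega'$. \qed

By (\ref{straight}), every $1$-minimizer from $0$ to $x$ has length at most $C_0n$. All paths from $0$ of at most this length visit only cubes $Q_z$ with
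\[
z\in\Lambda=\{z\in\Zm^d\;|\;|z|\leq C_0n+\sqrt d\}.
\]
If $\|\omega_z-\omega_z'\|\leq\delta/(3C_0n)$ on $\Lambda$, the costs of such a path in $\omega$ and $\omega'$ differ by at most $\delta/3$. Thus a $\delta/3$-minimizer for $\omega$ is a $\delta$-minimizer for $\omega'$. The same reasoning shows that passage times are continuous functions of $\omega$. Since $\cA$ is compact, we can therefore choose a $\delta$-minimizer $\gamma=\gamma(\omega)$ from $0$ to $x$ which is a Borel function on $\Omega$ with finitely many values. From now on $\gamma$ denotes this path.

\subsection*{Exploring the environment}

The next estimate bounds the variance by the amount of uncertainty that $\gamma$ meets along its way. It does not require stationarity.

\begin{lemma}\label{lem:front}
Let $\rho\geq1$, and let $\Pm'$ be a $\rho$-dependent probability measure on $\Omega$. Suppose there are deterministic $\beta_z\in\cB$ and $w_z\geq0$ such that $\beta_z-w_z\leq\omega_z\leq\beta_z$ for all $z$, $\Pm'$-almost surely. Let $I_j=[j\rho,(j+1)\rho)\cap[0,|\gamma|]$. Then the variance of $T$ under $\Pm'$ satisfies
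\be
\var'(T)\leq C+C\,\Em'\left[\sum_{j\geq0}\Big(\int_{I_j}w_{[\gamma(s)]}\,ds\Big)^2\right]. \label{front}
\ee
\end{lemma}

\noindent{\bf Proof of Lemma \ref{lem:front}:} For integers $i\geq0$, let $K_i=K_i(\omega)$ be the set of $z$ such that some path from $0$ to a point of $Q_z$ has cost less than $i\rho$. These sets are finite and increasing, and $K_0=\emptyset$.

We claim that if $\omega'=\omega$ on $K=K_i(\omega)$, then the paths from $0$ of cost less than $i\rho$ are the same in the two environments, and have the same costs. A path of $\omega$-cost less than $i\rho$ stays in the cubes of $K$, so its two costs agree. Conversely, suppose that a path of $\omega'$-cost less than $i\rho$ visits some other cube, and let $s_0$ be the infimum of the times at which it does so. Its two costs agree up to time $s_0$. Hence its $\omega$-cost up to time $s$ is less than $i\rho$ for all $s$ near $s_0$. At these times it lies in the cubes of $K$, contrary to the choice of $s_0$. This proves the claim.

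It follows that $\{K_i=K\}\in\sigma(\omega_K)$ for every $K$. Let $\cG_i$ consist of the events $E$ such that $E\cap\{K_i=K\}\in\sigma(\omega_K)$ for every $K$. Then $(\cG_i)$ is a filtration and $\cG_0$ is trivial. By the claim and Lemma \ref{lem:det}, $T$ is $\cG_M$-measurable for some deterministic $M\leq Cn$.

Removing a final piece of length $\rho/a$ from a path lowers its cost by at least $\rho$. So every point of $K_{i+1}$ is within distance $\rho/a+2\sqrt d$ of $K_i\cup\{0\}$. Define
\[
W_i=\big\{z\notin K_i\;\big|\;\dist(z,K_i\cup\{0\})\leq(1/a+2\sqrt d+1)\rho\big\},\qquad V_i=\Zm^d\setminus(K_i\cup W_i).
\]
Both sets are determined by $K_i$, and $\dist(V_i,K_{i+1})>\rho$. Let $T_i$ be the passage time from $0$ to $x$ after $\omega_z$ has been replaced by $\beta_z$ for every $z\in W_i$.

On the event $\{K_i=K\}$, the set $V_i$ is a fixed set $V$, and $T_i=\Phi_K(\omega_K,\omega_V)$ for a deterministic function $\Phi_K$. If $E\in\cG_{i+1}$, the event $E\cap\{K_i=K,\,K_{i+1}=K'\}$ belongs to $\sigma(\omega_{K'})$. When it is nonempty, $K\subset K'$ and $\dist(V,K')>\rho$, so that $\omega_V$ is independent of $\omega_{K'}$. Consequently,
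\[
\Em'[T_i\,|\,\cG_{i+1}]=\int\Phi_K(\omega_K,\tilde\omega_V)\,\Pm'(d\tilde\omega)\quad\text{on }\{K_i=K\}.
\]
Thus $\Em'[T_i\,|\,\cG_{i+1}]$ is $\cG_i$-measurable, and
\[
\Em'[T\,|\,\cG_{i+1}]-\Em'[T\,|\,\cG_i]=\Em'[T-T_i\,|\,\cG_{i+1}]-\Em'[T-T_i\,|\,\cG_i].
\]
The right side is an orthogonal projection of $T-T_i$. Summing over $i$ and using (\ref{compare}), we obtain
\be
\var'(T)\leq\sum_{i<M}\Em'(T_i-T)^2\leq2M\delta^2+2\,\Em'\left[\sum_{i<M}\Big(\int_{J_i}w_{[\gamma(s)]}\,ds\Big)^2\right], \label{front2}
\ee
where $J_i=\{s\;|\;[\gamma(s)]\in W_i\}$.

Let $c(s)$ be the cost of $\gamma$ up to time $s$, and suppose that $s\in J_i$. Since $[\gamma(s)]\notin K_i$, we have $c(s)\geq i\rho$. On the other hand, $\gamma(s)$ is within distance $C\rho$ of a point that can be reached from $0$ at cost at most $i\rho$. So Lemma \ref{lem:det} gives $c(s)\leq T(0,\gamma(s),\omega)+\delta\leq(i+C)\rho$. The function $c$ increases at a rate between $a$ and $b$. Therefore each $J_i$ meets at most $C$ of the intervals $I_j$, and each $I_j$ meets at most $C$ of the sets $J_i$. Now (\ref{front}) follows from (\ref{front2}), the Cauchy-Schwarz inequality, and $M\delta^2\leq C$. \qed

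\section{Proof of Theorem \ref{main}}\label{sec:main}

We will construct a finite family $Y=(Y_k)$ of independent variables, and then estimate the two terms in
\be
\var(T)=\Em\big[\var(T\,|\,Y)\big]+\var\big(\Em[T\,|\,Y]\big). \label{split}
\ee

\subsection*{Cells and corridors}

Let $\Theta$ be a $d\times d$ matrix whose entries differ from those of the identity by at most $1/(2d)$, and let $u\in[0,L)^d$. Put $f(z)=\Theta z+u$. The operator norm of $\Theta-I$ is at most $1/2$, so
\be
\tfrac12|z-z'|\leq|f(z)-f(z')|\leq\tfrac32|z-z'|. \label{bilip}
\ee
We define the set of {\em corridors} $U$ and the {\em cells} $B_k$, $k\in\Zm^d$, by
\begin{eqnarray*}
U&=&\{z\in\Zm^d\;|\;\dist(f_i(z),L\Zm)\leq R\text{ for some }i\},\\
B_k&=&\{z\in\Zm^d\setminus U\;|\;[f(z)/L]=k\}.
\end{eqnarray*}
By (\ref{bilip}), each cell has diameter at most $2\sqrt dL$, and distinct cells are at distance greater than $R$. Set
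\[
\rho=(2\sqrt d+2R)L,
\]
and let $I_j$ be the intervals of Lemma \ref{lem:front} for this value of $\rho$. The purpose of the tilt $\Theta$ is to prevent $\gamma$ from running along the corridors.

\begin{lemma}\label{lem:corridor}
There is a deterministic choice of $\Theta$ and $u$ for which
\[
\Em\left[\sum_j\big|\{s\in I_j\;|\;[\gamma(s)]\in U\}\big|^2\right]\leq C\,\frac{n\log L}{L}.
\]
\end{lemma}

We fix such a choice. Let $\cI=\{k\;|\;B_k\cap\Lambda\neq\emptyset\}$. Then $|\cI|\leq Cn^d$, and every cell visited by $\gamma$ has its index in $\cI$.

Partition $\cA$ into $N(1/L)$ Borel sets of diameter at most $1/L$. The {\em pattern} of the cell $B_k$ records, for each $z\in B_k$, which of these sets contains $\omega_z$. Each cell has at most $A$ possible patterns, for a number $A\geq1$ with $\log A\leq CL^dh(1/L)$. Some patterns may have extremely small probability, and we merge these into a single symbol $*$. Let
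\[
\varepsilon=\frac{e^{-L^2}}{A+1},
\]
and call a pattern {\em rare} if its probability is less than $\varepsilon$. Enlarge the probability space by independent Bernoulli variables $(\xi_k)_{k\in\cI}$ of mean $\varepsilon$, independent of $\omega$. Define
\[
Y_k=\left\{\begin{array}{ll}*,&\text{if $\xi_k=1$ or the pattern of $B_k$ is rare,}\\ \text{the pattern of $B_k$},&\text{otherwise.}\end{array}\right.
\]
Because the cells are separated, the variables $(Y_k)_{k\in\cI}$ are independent. By construction,
\be
\varepsilon\leq\Pm(Y_k=*)\leq e^{-L^2}, \label{star}
\ee
and every other value that $Y_k$ takes has probability at least $\varepsilon(1-\varepsilon)$. Thus Theorem \ref{tool} applies with $p=\varepsilon/2$. Since $d\geq2$ and $h\geq1$,
\be
\log(1/p)\leq CL^dh(1/L). \label{logp}
\ee

\begin{lemma}\label{lem:cond}
If $\Pm(Y=y)>0$, then the conditional law of $\omega$ given $Y=y$ is $\rho$-dependent.
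\end{lemma}

\noindent{\bf Proof of Lemma \ref{lem:cond}:} Suppose that $\dist(S,S')>\rho$. Let $\cI_1$ be the set of $k\in\cI$ with $\dist(B_k,S)\leq R$, let $\cI_2=\cI\setminus\cI_1$, and put
\[
S_1=S\cup\bigcup_{k\in\cI_1}B_k,\qquad S_2=S'\cup\bigcup_{k\in\cI_2}B_k.
\]
For $k\in\cI_1$ we have $\dist(B_k,S')>\rho-R-2\sqrt dL\geq R$. For $k\in\cI_2$ we have $\dist(B_k,S)>R$ by definition. Together with the separation of the cells, this gives $\dist(S_1,S_2)>R$. Hence the two $\sigma$-fields
\[
{\mathcal F}_i=\sigma\big(\omega_{S_i},(\xi_k)_{k\in\cI_i}\big),\quad i=1,2,
\]
are independent. The event $\{Y=y\}$ is the intersection of an event in ${\mathcal F}_1$ with an event in ${\mathcal F}_2$, so they remain independent after conditioning on it. \qed

\subsection*{Estimate of the conditional variance}

\begin{prop}\label{prop:inner}
We have $\Em[\var(T\,|\,Y)]\leq Cn\log L/L$.
\end{prop}

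The path $\gamma$ depends on the environment, and it may be attracted to the cells with $Y_k=*$. The following lemma limits this effect.

\begin{lemma}\label{lem:animal}
Let $Z$ be the number of $k\in\cI$ such that $Y_k=*$ and $[\gamma(s)]\in B_k$ for some $s$. Then $\Em[Z]\leq Cn/L^3$.
\end{lemma}

\noindent{\bf Proof of Proposition \ref{prop:inner}:} Condition on $Y=y$. Suppose that $z\in B_k$ with $k\in\cI$ and $y_k\neq*$. Then $\omega_z$ lies in a prescribed subset of $\cA$ of diameter at most $1/L$. We choose an element $\alpha_z$ of this subset, and put $\beta_z=\min(b,\alpha_z+1/L)$ and $w_z=2/L$. For all other $z$ we put $\beta_z\equiv b$ and $w_z=b$. By Lemma \ref{lem:cond}, the conditional law of $\omega$ satisfies the hypotheses of Lemma \ref{lem:front}.

Let $U^*$ be the union of the cells with $Y_k=*$. At the sites visited by $\gamma$ we have $w\leq2/L+b1_U+b1_{U^*}$. Apply (\ref{front}) and average over $y$ to get
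\begin{eqnarray*}
\Em[\var(T\,|\,Y)]&\leq&C+C\,\Em\Big[\sum_j\frac{|I_j|^2}{L^2}\Big]+C\,\Em\Big[\sum_j\big|\{s\in I_j\;|\;[\gamma(s)]\in U\}\big|^2\Big]\\
&&+\;C\,\Em\Big[\sum_j\big|\{s\in I_j\;|\;[\gamma(s)]\in U^*\}\big|^2\Big].
\end{eqnarray*}
The first sum is at most $\rho|\gamma|/L^2\leq Cn/L$. The second is controlled by Lemma \ref{lem:corridor}. By Lemma \ref{lem:det}, $\gamma$ spends time at most $CL$ in any one cell, so the third sum is at most $\rho\cdot CLZ$. Its expectation is at most $Cn/L$, by Lemma \ref{lem:animal}. \qed

\subsection*{Estimate of the variance of the conditional mean}

\begin{prop}\label{prop:outer}
We have $\var(\Em[T\,|\,Y])\leq CL^{d+1}h(1/L)\,n/\log n$.
\end{prop}

\noindent{\bf Proof of Proposition \ref{prop:outer}:} Let $m=\lfloor n^{1/4}\rfloor$ and $D=\{0,\dots,m-1\}^d$. Define
\[
F=\frac1{m^d}\sum_{z\in D}T(z,z+x,\omega),\qquad G=\Em[F\,|\,Y].
\]
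The triangle inequality gives $|F-T|\leq Cm$, and so
\be
\var(\Em[T\,|\,Y])\leq2\var(G)+Cn^{1/2}. \label{TtoG}
\ee
For $z\in D$, let $\gamma_z=z+\gamma(\tau_z\omega)$, where $(\tau_z\omega)_{z'}=\omega_{z+z'}$. This is a $\delta$-minimizer from $z$ to $z+x$.

For $k\in\cI$, let $B_k^+$ be the set of sites within distance $R$ of $B_k$. It meets no other cell. Let $F_k$ be obtained from $F$ by replacing $\omega_z$ with the constant $b$ for all $z\in B_k^+$. The pair $(F_k,(Y_j)_{j\neq k})$ is a function of $(\xi_j)_{j\neq k}$ and of $\omega$ outside $B_k^+$, so it is independent of $Y_k$. Therefore $\Em[F_k\,|\,Y]$ does not depend on $Y_k$, and $\Delta_kG=\Delta_k\Em[F-F_k\,|\,Y]$. It follows that
\be
\|\Delta_kG\|_2\leq\|F_k-F\|_2,\qquad\|\Delta_kG\|_1\leq2\|F_k-F\|_1. \label{infl}
\ee
By (\ref{compare}),
\be
0\leq F_k-F\leq\delta+b\,\pi_k,\qquad\text{where}\quad\pi_k=\frac1{m^d}\sum_{z\in D}\big|\{s\;|\;[\gamma_z(s)]\in B_k^+\}\big|. \label{pik}
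\ee
Lemma \ref{lem:det} shows that $\pi_k\leq CL$. Each site belongs to at most $C$ of the sets $B_k^+$, so $\sum_k\pi_k\leq Cn$.

Next we bound the mean of $\pi_k$. By stationarity,
\[
\Em[\pi_k]=\frac1{m^d}\,\Em\left[\int_0^{|\gamma|}\#\{z\in D\;|\;[\gamma(s)]+z\in B_k^+\}\,ds\right].
\]
The integrand is at most $\#B_k^+\leq CL^d$. It vanishes unless $[\gamma(s)]\in B_k^+-D$, and this set has diameter at most $Cm$, because $L\leq\log n\leq Cm$. Using Lemma \ref{lem:det} and $d\geq2$, we find that
\[
\Em[\pi_k]\leq CL^dm^{1-d}\leq CL^d/m.
\]
Since $\delta^2|\cI|\leq C$, these bounds together with (\ref{infl}) and (\ref{pik}) give
\begin{eqnarray*}
\sum_k\|\Delta_kG\|_2^2&\leq&C+C\sum_k\Em[\pi_k^2]\;\leq\;CLn,\\
\sum_k\|\Delta_kG\|_1^2&\leq&C+C\sum_k(\Em[\pi_k])^2\;\leq\;C\frac{L^dn}{m}\;\leq\;C_1n^{4/5}.
\end{eqnarray*}
If $\var(G)\geq C_1n^{9/10}$, the logarithm on the left side in Theorem \ref{tool} is at least $\frac1{10}\log n$. Recalling (\ref{logp}), we conclude that in all cases
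\[
\var(G)\leq C_1n^{9/10}+\frac{CL^{d+1}h(1/L)\,n}{\log n}.
\]
The proposition follows from this and (\ref{TtoG}), since $n^{9/10}\leq Cn/\log n$. \qed

Inserting Propositions \ref{prop:inner} and \ref{prop:outer} into (\ref{split}) gives (\ref{mainbound}). It remains to prove Lemmas \ref{lem:corridor} and \ref{lem:animal}.

\section{Proofs of the technical estimates}\label{sec:tech}

\subsection*{Proof of Lemma \ref{lem:corridor}}

Choose the entries of $\Theta$ and $u$ independently and uniformly in their allowed ranges, independently of $\omega$, and write $P$ for their law. We first show that
\be
P(z\in U,\;z'\in U)\leq\frac CL\left(\frac1L+\frac1{1+|z-z'|}\right),\quad\forall\;z,z'\in\Zm^d. \label{twopoint}
\ee
Let $E_i(z)$ be the event that $\dist(f_i(z),L\Zm)\leq R$. Given $\Theta$, it has probability at most $2R/L$. This proves (\ref{twopoint}) for $z=z'$. For $i\neq i'$, the events $E_i(z)$ and $E_{i'}(z')$ are independent, so their intersection has probability at most $C/L^2$.

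Now suppose that $v=z-z'\neq0$, and let $\theta_i$ be the $i$-th row of $\Theta$. On $E_i(z)\cap E_i(z')$ we have
\be
\dist(\theta_i\cdot v,L\Zm)\leq2R. \label{resonance}
\ee
Choose $j$ with $|v_j|\geq|v|/\sqrt d$. Given the other entries of $\theta_i$, the variable $\theta_i\cdot v$ is uniform on an interval of length $\lambda=|v_j|/d$. The points of this interval within distance $2R$ of $L\Zm$ have measure at most $4R(\lambda/L+1)$. So (\ref{resonance}) has probability at most $C(1/L+1/|v|)$. As (\ref{resonance}) depends only on $\Theta$, we get
\[
P(E_i(z)\cap E_i(z'))\leq\frac CL\left(\frac1L+\frac1{|v|}\right).
\]
Summing over the pairs $i,i'$ proves (\ref{twopoint}).

For fixed $\omega$, the sum in the lemma is at most
\[
\iint_{|s-t|\leq\rho}1_U([\gamma(s)])\,1_U([\gamma(t)])\,ds\,dt,
\]
where $s$ and $t$ range over $[0,|\gamma|]$. By (\ref{straight}), $1+|s-t|\leq C(1+|[\gamma(s)]-[\gamma(t)]|)$. Hence, by (\ref{twopoint}), the mean of the double integral under $P$ is at most
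\[
\frac{C|\gamma|}{L}\int_0^\rho\left(\frac1L+\frac1{1+r}\right)dr\leq C\,\frac{n\log L}L.
\]
Taking the expectation in $\omega$ and using Fubini's theorem, we find a pair $(\Theta,u)$ with the required property. \qed

\subsection*{Proof of Lemma \ref{lem:animal}}

This is a counting argument of the kind used for greedy lattice animals \cite{CGGK}. Put $\gamma(s)=x$ for $s>|\gamma|$, let $M=\lceil C_0n/L\rceil$, and define
\[
k_j=\big[f([\gamma(jL)])/L\big],\quad0\leq j\leq M.
\]
The index $k_0$ is deterministic. By (\ref{bilip}) there is a constant $C_2$ such that $|k_{j+1}-k_j|\leq C_2$ for every $j$, and such that the index of every cell visited by $\gamma$ is within distance $C_2$ of some $k_j$.

There are at most $C^M$ sequences that start at $k_0$ and have steps of length at most $C_2$. To each of them associate the set $\Gamma$ of indices in $\cI$ within distance $C_2$ of the sequence, so that $|\Gamma|\leq CM$. Let $Z_\Gamma=\#\{k\in\Gamma\;|\;Y_k=*\}$. Then $Z\leq\max_\Gamma Z_\Gamma$. By independence and (\ref{star}),
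\[
\Em\big[e^{L^2Z_\Gamma}\big]\leq\big(1+e^{L^2}e^{-L^2}\big)^{|\Gamma|}=2^{|\Gamma|}.
\]
Jensen's inequality now gives
\[
L^2\,\Em[Z]\leq\log\sum_\Gamma\Em\big[e^{L^2Z_\Gamma}\big]\leq CM\leq Cn/L,
\]
as claimed. \qed

\section{Appendix}\label{sec:app}

\noindent{\bf Proof of Corollary \ref{cor:lattice}:} Let $X$ be the union of the edges of $\Zm^d$. Set $\omega_z(y,v)=t_{\{z,z+e_i\}}$ if $v=\pm e_i$, and $\omega_z(y,v)=b$ for all other $v$. The open segment from $z$ to $z+e_i$ lies in $Q_z$, and a path gains nothing by turning back inside an edge. So (\ref{Tdef}) is the usual passage time between vertices. The field $\omega$ is stationary and $(R+2)$-dependent. It takes values in a set $\cA$ isometric to $[a,b]^d$ with the maximum norm, so $h(1/L)\leq C\log L$. Now apply (\ref{mainbound}) with $L=\max\{2,(\log|x|)^{1/(d+2)}\}$. \qed

\noindent{\bf Proof of Corollary \ref{cor:HJ}:} Let $\sigma(y,v)=\max\{p\cdot v\;|\;H(p,y)\leq\mu\}$. The classical representation formula for maximal subsolutions \cite{Lio,FaS} states that $m_\mu(x)$ is the infimum of $\int\sigma(\gamma,\gamma')\,ds$ over Lipschitz curves from $0$ to $x$.

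By coercivity, continuity, and $H(0,y)\leq0<\mu$, there are deterministic $0<a<b$ such that the set $\{p\;|\;H(p,y)\leq\mu\}$ lies between the balls of radii $a$ and $b$ about the origin. Thus $a\leq\sigma(y,v)\leq b$ for $|v|=1$, and $\sigma$ is $b$-Lipschitz in $v$. Let $\psi$ be the modulus of continuity of $H$ on $\{|p|\leq b\}\times\Rm^d$. If $H(p,y)\leq\mu$ and $t=\mu/(\mu+\psi(|y-y'|))$, then convexity gives $H(tp,y')\leq\mu$. Hence
\[
|\sigma(y,v)-\sigma(y',v)|\leq\frac b\mu\,\psi(|y-y'|),\quad|v|=1.
\]
Since $\sigma$ is continuous, the infimum may be restricted to piecewise linear curves. So $m_\mu(x)=T(0,x,\omega)$, with $X=\Rm^d$ and $\omega_z(y,v)=\sigma(z+y,v)$.

The field $\omega$ is stationary and $(R+\sqrt d)$-dependent. It takes values in a closed equicontinuous subset $\cA$ of $\cB$, which is compact, and the first assertion follows from Theorem \ref{main}. If $\psi$ is linear, we may take $\cA$ to be uniformly Lipschitz on the $(2d-1)$-dimensional set $[0,1)^d\times S^{d-1}$. Discretizing both the arguments and the values gives $h(1/L)\leq CL^{2d-1}\log L$, where $C$ now depends on $H$ and $\mu$. The second assertion follows from (\ref{mainbound}) with $L=\max\{2,(\log|x|)^{1/(3d+1)}\}$. \qed

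\noindent{\bf Proof of Theorem \ref{tool}:} Write $\Ent(g^2)=\Em[g^2\log(g^2/\Em g^2)]$. For a probability measure on a finite set whose smallest atom has mass $q\leq1/2$, Diaconis and Saloff-Coste \cite[Theorem A.1]{DSC} proved that
\[
\Ent(g^2)\leq\frac{\log(1/q-1)}{1-2q}\,\var(g),
\]
with the constant read as $2$ when $q=1/2$. This constant decreases in $q$, so it is at most $2\log(1/p)$ when $q\geq p$ and $p\leq1/4$. By tensorization of entropy, every function $g$ of $Y$ satisfies
\be
\Ent(g^2)\leq2\log(1/p)\sum_j\|\Delta_jg\|_2^2. \label{LSI}
\ee
Order $\cI$, and let $g_k=\Em[\Delta_kG\,|\,(Y_j)_{j\leq k}]$ be the martingale differences of $G$. Then $\sum_k\|g_k\|_2^2=\var(G)$ and $\|g_k\|_1\leq\|\Delta_kG\|_1$. The operator $\Delta_j$ commutes with these conditional expectations, so $\sum_k\|\Delta_jg_k\|_2^2=\|\Delta_jG\|_2^2$. Applying (\ref{LSI}) to each $g_k$ and summing gives
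\[
\sum_k\Ent(g_k^2)\leq2\log(1/p)\sum_j\|\Delta_jG\|_2^2.
\]
Jensen's inequality for the measure with density $g^2/\|g\|_2^2$ shows that $\Ent(g^2)\geq\|g\|_2^2\log(\|g\|_2^2/\|g\|_1^2)$. By the log-sum inequality, applied to the nonzero $g_k$,
\[
\sum_k\Ent(g_k^2)\geq\var(G)\log\frac{\var(G)}{\sum_k\|g_k\|_1^2}\geq\var(G)\log\frac{\var(G)}{\sum_k\|\Delta_kG\|_1^2}.
\]
The two displays together prove the theorem. \qed

\end{document}
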